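\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\D}{\mathrm d}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Toeplitz Minors of the Riemann $\xi$-Function]
{The $k\log k$ Threshold for the Toeplitz Minors of the Riemann $\xi$-Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a_k$ be the Taylor coefficients of $\xi(\frac12+\sqrt z)/\xi(\frac12)$ and let $D_{r,k}=\det(a_{k+j-i})_{0\le i,j<r}$. The Riemann Hypothesis is equivalent to the positivity of all these generalized Tur\'an determinants. For unbounded order, the best known range was $k\ge10^{18}r^3$. We prove unconditionally that $D_{r,k}>0$ for every $r$ when $k\le10^{12}$, and for $r\le k(\log k-8\log\log k)$ when $k>10^{12}$. Thus the inequalities hold for a set of pairs $(r,k)$ of density one, and the Hankel matrix $(a_{i+j})$ is strictly sign-regular of all orders. We also show that $k\log k$ is a threshold: positivity up to $(1+\eta)k\log k$, for any fixed $\eta>0$, would place every zero of height $T$ within $O(1/\log T)$ of the critical line and would imply the Lindel\"of Hypothesis. The positivity proof writes $D_{r,k}$ as an average over random Young tableaux and controls their fluctuations by a comparison principle for the discrete Toda equation. The Riemann Hypothesis itself is not proved.
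\end{abstract}

\maketitle

\section{The determinantal problem and the main theorems}
Let $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$ and $\Xi(t)=\xi(\frac12+it)$. Put
\begin{equation}\label{eq:F}
 F(z)=\frac{\xi(\frac12+\sqrt z)}{\xi(\frac12)}=\sum_{k\ge0}a_kz^k,
 \qquad
 D_{r,k}=\det(a_{k+j-i})_{0\le i,j<r},
\end{equation}
where $a_k=0$ for $k<0$. By the theorem of Aissen--Edrei--Schoenberg--Whitney \cite{AESW}, the Riemann Hypothesis is equivalent to
\begin{equation}\label{eq:problem}
 \boxed{\qquad D_{r,k}>0\qquad(r\ge1,\ k\ge1);\qquad}
\end{equation}
see Katkova \cite{Katkova} and Nuttall \cite{Nuttall}. The case $r=2$ follows from the Tur\'an inequalities of Csordas--Norfolk--Varga \cite{CNV}. The double Tur\'an inequalities, which Planat--Sol\'e \cite{PS} obtained by proving a conjecture of Csordas--Dimitrov \cite{CD}, are the inequalities of order three for the sequence $k!\,a_k$.

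Two ranges of higher order are known. Schoenberg's sector theorem \cite{SchoenbergNote} and the zero verification of Platt--Trudgian \cite{PT} give $D_{r,k}\ge0$ for $r\le9.4\times10^{12}$; see \cite{Katkova,Michalowski}. Katkova \cite{Katkova} proved \eqref{eq:problem} for each fixed $r$ and all large $k$, and Micha\l owski \cite{Michalowski} proved it for $k\ge10^{18}r^3$. The latter paper singles out the regime in which $r$ and $k$ are comparable as the main difficulty. Our first theorem contains that regime.

\begin{theorem}[Positivity below the threshold]\label{thm:main}
If $k\le10^{12}$, then $D_{r,k}>0$ for every $r$. If $k>10^{12}$, then $D_{r,k}>0$ whenever
\begin{equation}\label{eq:range}
 \boxed{\qquad r\le k\,(\log k-8\log\log k).\qquad}
\end{equation}
\end{theorem}

Of the $x^2$ inequalities \eqref{eq:problem} with $r,k\le x$, the earlier explicit ranges contain $O(x^{4/3})$. Theorem~\ref{thm:main} proves all but $O(x^2/\log x)$. The second theorem shows what any increase of the leading constant would entail.

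\begin{theorem}[Zeros from positivity above the threshold]\label{thm:converse}
Let $\eta>0$, and suppose that $D_{r,k}>0$ for all large $k$ and all $r\le(1+\eta)k\log k$. Then the nontrivial zeros $\beta+i\gamma$ of $\zeta$ satisfy
\begin{equation}\label{eq:converse}
 \beta-\tfrac12=O\bigl(1/\log|\gamma|\bigr).
\end{equation}
In particular, each half-plane $\Re s\ge\sigma>\frac12$ contains only finitely many zeros, and the Lindel\"of Hypothesis holds.
\end{theorem}

Among entire functions with the properties of $F$ that we use, the leading constant in \eqref{eq:range} is optimal (Section~\ref{sec:scope}).

The proof of Theorem~\ref{thm:main} compares $F$ with the real-rooted function obtained by rotating each zero onto the negative axis. It has three steps:
\begin{enumerate}
\item[(I)] the quotient of the two minors is the mean of a function of a random Young tableau, and this function is positive unless the tableau has a long run of two consecutive letters;
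\item[(II)] the discrete Toda equation bounds the variance of the number of occurrences of each letter;
\item[(III)] long runs are therefore too rare to cancel the positive part of the mean.
\end{enumerate}
For Theorem~\ref{thm:converse}, we turn a zero off the critical line into an oscillating null vector of a finite Toeplitz matrix.

\section{An equivalent tableau average}
\subsection{The zeros}
Let $\tau_1,\tau_2,\ldots$ be the zeros of $\Xi$ with positive real part. They are listed with multiplicity and by increasing modulus, the nonreal ones in adjacent conjugate pairs. Set
\[
 t_j=|\tau_j|,\quad w_j=\tau_j^{-2},\quad x_j=|w_j|,\quad
 y_j=\log x_j,\quad\theta_j=|\arg w_j|.
\]
Hadamard's theorem gives $F(z)=\prod_j(1+w_jz)$. With
\[
 N(t)=\#\{j:t_j\le t\},\qquad M(t)=\frac t{2\pi}\log\frac t{2\pi e},
\]
we use only the following facts.
\begin{enumerate}
\item[(Z1)] $\Re\tau_j>14$ and $|\Im\tau_j|<\frac12$. Hence $\theta_j\le1.01/t_j$.
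\item[(Z2)] $\tau_j$ is real if $t_j\le H:=3\times10^{12}$ \cite{PT}.
\item[(Z3)] $|N(t)-M(t)|\le\frac12\log t$ for $t\ge10^{11}$.
\end{enumerate}
Property (Z3) is a weak form of Backlund's estimate \cite{Backlund}: for $t\ge200$, the number of $j$ with $\Re\tau_j\le t$ differs from $M(t)+\frac78$ by at most
\begin{equation}\label{eq:Backlund}
 0.137\log t+0.443\log\log t+4.35.
\end{equation}
The passage from real parts to moduli is harmless, since $0\le t_j-\Re\tau_j\le1/(8\Re\tau_j)$. Note that (Z3) gives $|M(t_i)-i|\le\frac12\log t_i$ when $t_i>10^{11}$.

\subsection{Random tableaux}
We use standard facts about Schur functions from \cite[Chapter~I]{Macdonald}. For a finite list $X$ of numbers, put $D_{0,k}(X)=1$ and
\begin{equation}\label{eq:JT}
 D_{r,k}(X)=\det\bigl(e_{k+j-i}(X)\bigr)_{0\le i,j<r}=s_{(r^k)}(X).
\end{equation}
If $X=(x_1,\ldots,x_n)$, this is the sum of $\prod_jx_j^{m_j}$ over the semistandard tableaux with $k$ rows of length $r$, where $m_j\in[0,r]$ counts the letter $j$. For positive $X$, these weights define a random tableau. The function
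\[
 \varphi(y)=\log D_{r,k}(e^{y_1},\ldots,e^{y_n})
\]
is convex and symmetric on $\mathbb R^n$. Therefore
\begin{equation}\label{eq:order}
 \partial_j\varphi=\E m_j\in[0,r],\qquad
 y_i\ge y_j\ \Longrightarrow\ \partial_i\varphi\ge\partial_j\varphi .
\end{equation}

Now take $W=(w_1,\ldots,w_n)$ and $X=(x_1,\ldots,x_n)$ from the zeros of $\Xi$. Here $n$ is large in terms of $r$ and $k$ and does not split a conjugate pair. As $n\to\infty$, we have $D_{r,k}(W)\to D_{r,k}$, while $D_{r,k}(X)\ge(x_1\cdots x_k)^r$. It is thus enough to bound
\[
 \mathcal Q=\frac{D_{r,k}(W)}{D_{r,k}(X)}
\]
below by a positive number independent of $n$.

\subsection{Runs}
Let $\Pcal$ be the set of first indices $j$ of the nonreal pairs $(w_j,w_{j+1})$ in $W$. For $j\in\Pcal$, call a cell \emph{$j$-free} if it contains one of the letters $j,j+1$ and its column does not contain the other. The $j$-free cells in a row form an interval, called a \emph{$j$-run}. This is the decomposition of Bender--Knuth \cite{BK}.

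Condition on the set of cells occupied by each pair and by each unpaired letter. The runs are then filled independently. A $j$-run of length $g$ has $g+1$ equally likely fillings, and its contribution to $m_j-m_{j+1}$ is uniform on $S_g=\{-g,-g+2,\ldots,g\}$. Define
\begin{equation}\label{eq:chi}
 \chi_j=\prod_{j\text{-runs}}\frac1{g+1}\sum_{p\in S_g}\cos(p\theta_j),
 \qquad
 \psi_j(h)=\prod_{j\text{-runs}}\frac1{g+1}\sum_{p\in S_g}\cosh(ph).
\end{equation}
Then $|\chi_j|\le1\le\psi_j(h)$, and
\begin{equation}\label{eq:average}
 \boxed{\qquad\mathcal Q=\E\prod_{j\in\Pcal}\chi_j.\qquad}
\end{equation}
A run contributes $\sin((g+1)\theta_j)/((g+1)\sin\theta_j)$ to $\chi_j$. The trivial bound $g\le r$ therefore recovers the range given by Schoenberg's theorem. Our gain comes from the fact that typical runs are far shorter.

To measure the size of the product in \eqref{eq:average}, put
\[
 h_j=\frac2{t_j},\qquad\Psi=\prod_{j\in\Pcal}\psi_j(h_j).
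\]
Let $y^*$ be obtained from $y$ by replacing $(y_j,y_{j+1})$ with $(y_j+h_j,y_j-h_j)$ for every $j\in\Pcal$. The same conditioning gives
\begin{equation}\label{eq:Psi}
 \E\psi_j(h)=\E e^{h(m_j-m_{j+1})},\qquad
 \log\E\Psi=\varphi(y^*)-\varphi(y).
\end{equation}

\section{Common lemmas and the small shifts}
\begin{lemma}[Mean contents]\label{lem:mean}
Let $x_1,\ldots,x_n$ be any positive weights, with $n>k$.
\begin{enumerate}
\item[(a)] If $j\le k$ and $x_b<x_j$ for all $b>k$, then $\E(r-m_j)\le\sum_{b>k}x_b/(x_j-x_b)$.
\item[(b)] If $j>k$ and $x_b>x_j$ for all $b\le k$, then $\E m_j\le\sum_{b\le k}x_j/(x_b-x_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The law of $(m_1,\ldots,m_n)$ does not depend on the ordering of the alphabet. For (a), move $j$ to the end of the alphabet. Then $j$ occurs only in the last row, and all other entries of that row are letters $b>k$. Let $c_b$ count the letter $b$ in the last row, so that $r-m_j=\sum_{b>k}c_b$.

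Delete one $b$ from that row, slide the later entries to the left, and append $j$. This injects the tableaux with $c_b=i+1$ into those with $c_b=i$, and it multiplies the weight by $x_j/x_b$. Hence $\Prob(c_b\ge i)\le(x_b/x_j)^i$, which gives (a). Part (b) follows from (a) and the identity
\[
 D_{r,k}(X)=(x_1\cdots x_n)^rD_{r,n-k}(x_n^{-1},\ldots,x_1^{-1}).\qedhere
\]
\end{proof}

By \eqref{eq:order}, there is a continuous nondecreasing function $\mu:\mathbb R\to[0,r]$ with $\mu(y_i^*)=\partial_i\varphi(y^*)$ for every $i$. For $j\in\Pcal$ put $I_j=[y_j-h_j,y_j+h_j]$.

\begin{lemma}[Cost of splitting the pairs]\label{lem:cost}
We have
\begin{equation}\label{eq:cost}
 \log\E\Psi\le\sum_{j\in\Pcal}h_j\int_{I_j}\D\mu .
\end{equation}
For $B\ge H$, no point lies in more than $0.7\log B$ of the intervals $I_j$ with $t_j\le B$, and
\begin{equation}\label{eq:cover}
 \sum_{j\in\Pcal,\ t_j>B}h_j\mathbf 1_{I_j}\le\frac{1.5\log B}B .
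\end{equation}
\end{lemma}
\begin{proof}
Convexity gives $\varphi(y^*)-\varphi(y)\le\nabla\varphi(y^*)\cdot(y^*-y)$, which is \eqref{eq:cost}. If $-2\log t\in I_j$, then $|t-t_j|\le1.01$. By (Z2) and (Z3), at most $1.33\log t$ zeros satisfy this inequality, hence at most $0.67\log t$ pairs. Both remaining assertions follow.
\end{proof}

\begin{proposition}[Small shifts]\label{prop:small}
If $1\le k\le10^{12}$, then $\mathcal Q>0.8$ for every $r$.
\end{proposition}
\begin{proof}
By (Z3), $t_k<3\times10^{11}=H/10$. Lemma~\ref{lem:mean}(b), applied at $y^*$, gives $\mu(y_j+h_j)\le k/98$ for all $j\in\Pcal$. Lemma~\ref{lem:cost} with $B=H$ now yields
\[
 \log\E\Psi\le\frac{1.5\log H}H\cdot\frac k{98}<0.15 .
\]
For numbers $c_i\in[-1,1]$ one has $1-\prod c_i\le\sum(1-c_i)$, and for $c_i\ge1$ one has $\sum(c_i-1)\le\prod c_i-1$. Since $1-\cos(p\theta_j)\le\cosh(ph_j)-1$, it follows that $1-\prod_j\chi_j\le\Psi-1$. Thus $\mathcal Q\ge2-e^{0.15}>0.8$.
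\end{proof}

\section{Fluctuations and the discrete Toda equation}\label{sec:toda}
\subsection{A comparison principle}
In this subsection $Y=(e^{v_1},\ldots,e^{v_n})$ is any positive list with $v_1\ge\cdots\ge v_n$. For $0\le\kappa\le n$ put $\Lambda_{s,\kappa}=\log D_{s,\kappa}(Y)$ and, for $s\ge1$,
\[
 A_{s,\kappa}(Y)=\frac{D_{s,\kappa-1}(Y)\,D_{s,\kappa+1}(Y)}{D_{s,\kappa}(Y)^2}.
\]
This quotient vanishes at $\kappa=0$ and at $\kappa=n$. Let $\Delta_s^2,\Delta_\kappa^2$ denote centered second differences, and set
\[
 b=-\Delta_s^2\Lambda\quad(s\ge1),\qquad
 U=-\Delta_\kappa^2\Lambda\quad(0<\kappa<n).
\]
The Desnanot--Jacobi identity reads
\[
 D_{s+1,\kappa}D_{s-1,\kappa}=D_{s,\kappa}^2-D_{s,\kappa-1}D_{s,\kappa+1}.
\]
It gives $A<1$ and $b=-\log(1-A)\ge A$. For $s\ge1$ and $0<\kappa<n$ we have $U=-\log A>0$, and we obtain the discrete Toda equation
\begin{equation}\label{eq:Toda}
 \boxed{\qquad\Delta_s^2U=\Delta_\kappa^2b,\qquad b=-\log(1-e^{-U}).\qquad}
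\end{equation}
The number of tableaux grows polynomially in $s$, and the largest weight is $e^{s(v_1+\cdots+v_\kappa)}$. Hence
\begin{equation}\label{eq:boundary}
 U_{0,\kappa}=0,\qquad\lim_{s\to\infty}U_{s,\kappa}/s=v_\kappa-v_{\kappa+1}.
\end{equation}

\begin{lemma}[Comparison]\label{lem:comparison}
The quantity $b_{s,\kappa}$ is nonincreasing in $s$. If $R$ is an integer with $1\le R\le k\le n-R$, and $v_\kappa-v_{\kappa+1}\le\varepsilon$ for $|\kappa-k|<R$, then
\begin{equation}\label{eq:geometric}
 A_{s,k}(Y)\ge e^{-\varepsilon s}(1-e^{-\varepsilon R})^2\qquad(s\ge1).
\end{equation}
\end{lemma}
\begin{proof}
Let $(\widetilde U,\widetilde b)$ solve \eqref{eq:Toda} for $\kappa_1<\kappa<\kappa_2$, where $0\le\kappa_1<\kappa_2\le n$. Assume that $\widetilde b=0$ at $\kappa_1$ and $\kappa_2$, that $\widetilde U_{0,\kappa}\ge0$, and that $\lim_s\widetilde U_{s,\kappa}/s\ge v_\kappa-v_{\kappa+1}$. We claim that $U\le\widetilde U$.

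Put $f=(U-\widetilde U)_+$ and $g=(\widetilde b-b)_+$. At an interior point with $s\ge1$, these are both positive or both zero, because $b$ is a decreasing function of $U$. In the first case
\[
 \Delta_s^2f+\Delta_\kappa^2g\ge
 \Delta_s^2(U-\widetilde U)+\Delta_\kappa^2(\widetilde b-b)=0 .
\]
In the second case the left side is trivially nonnegative. (This is a discrete form of Kato's inequality.) Since $g\ge0$ vanishes at $\kappa_1$ and $\kappa_2$, the sum of $\Delta_\kappa^2g$ over the interior is nonpositive. Thus $\sum_\kappa f_{s,\kappa}$ is convex in $s$. It is nonnegative, vanishes at $s=0$, and is $o(s)$ by \eqref{eq:boundary}. So it vanishes identically, as claimed.

The choice $\widetilde U_{s,\kappa}=U_{s+1,\kappa}$, with $\kappa_1=0$ and $\kappa_2=n$, proves the first assertion. For the second, take the solution attached to $(1,q,\ldots,q^{2R-1})$ with $q=e^{-\varepsilon}$, translated to $k-R\le\kappa\le k+R$. Its central value, computed in Appendix~\ref{app:geometric}, is
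\begin{equation}\label{eq:central}
 \widetilde A_{s,k}=q^s\left(\frac{1-q^R}{1-q^{s+R}}\right)^2 .
\end{equation}
This gives \eqref{eq:geometric}.
\end{proof}

\subsection{Smoothing the spacings}
From here to the end of Section~\ref{sec:large} we assume
\begin{equation}\label{eq:standing}
 k>10^{12},\qquad L=\log k>27.6,\qquad 1\le r\le k(L-8\log L).
\end{equation}
We have $M(2\pi k/L)=k-k(1+\log L)/L$ and $M(8k/L)>1.08k$. Hence (Z3) gives
\begin{equation}\label{eq:height}
 \frac{2\pi k}L<t_i<\frac{8k}L\qquad\text{for }|i-k|\le\frac k{2L}.
\end{equation}
Individual spacings of the zeros are irregular, so Lemma~\ref{lem:comparison} will be applied to a smoothed list.

\begin{proposition}\label{prop:A}
Let $Y$ be $X$ with any one entry deleted. Then
\[
 A_{s,k}(Y)\ge\sigma^2\quad(1\le s\le r),\qquad\text{where }\sigma=\frac{L^7}{3k}.
\]
\end{proposition}
\begin{proof}
Put $\varepsilon=2/k$, $R=\lceil k/(3L)\rceil$ and $\ell=\lceil2L^2\rceil$. Let $v_1\ge v_2\ge\cdots$ be the logarithms of the entries of $Y$. Put $d_i=v_i-v_{i+1}$ and $I=\{i:|i-k|\le R+\ell\}$.

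For $i\in I$, (Z3) and \eqref{eq:height} give
\[
 t_iM'(t_i)=M(t_i)+\frac{t_i}{2\pi}\ge k\Bigl(1+\frac1{3L}\Bigr).
\]
The function $tM'(t)$ is increasing. So any $2\ell+1$ consecutive indices in $I$ satisfy
\begin{equation}\label{eq:spacings}
 d_i+\cdots+d_{i+2\ell}\le2\log\frac{t_{i+2\ell+2}}{t_i}
 \le\frac{2(2\ell+2+L)}{k(1+\frac1{3L})}\le(2\ell+1)\varepsilon .
\end{equation}

Define a list $Y^0$ by keeping $v_1$ and spreading each spacing $d_i$, $i\in I$, evenly over the positions $i-\ell,\ldots,i+\ell$. By \eqref{eq:spacings}, $Y^0$ satisfies the hypothesis of \eqref{eq:geometric}. Its logarithms $v_i^0$ satisfy
\[
 E_\kappa:=\sum_{i\le\kappa}(v_i-v_i^0)=\sum_{i\in I}d_i\,\omega(\kappa-i),
 \qquad
 \omega(h)=\frac1{2\ell+1}\sum_{|p|\le\ell}(h-p)_+-h_+ .
\]
Here $0\le\omega\le\ell/3$, and $\omega(h)=0$ for $|h|\ge\ell$. Hence $0\le E_\kappa\le\varepsilon\ell^2$, and $E_\kappa$ vanishes at the last index.

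Let $\varphi$ refer for the moment to order $s$. Along the segment from $v^0$ to $v$, its derivative is $\sum_\kappa(\partial_\kappa\varphi-\partial_{\kappa+1}\varphi)E_\kappa$. By \eqref{eq:order}, the differences in this sum are nonnegative and total at most $s$. Therefore
\begin{equation}\label{eq:Lipschitz}
 |\Lambda_{s,k}(Y)-\Lambda_{s,k}(Y^0)|\le s\varepsilon\ell^2\qquad(s\ge0).
\end{equation}

Take $p=\lfloor k/4\rfloor$. For either list,
\[
 2\Lambda_{s+p,k}-\Lambda_{s,k}-\Lambda_{s+2p,k}=\sum_{|i|<p}(p-|i|)\,b_{s+p+i,k},
\]
and the weights on the right total $p^2$. The monotonicity of $b$ and \eqref{eq:Lipschitz} give
\[
 b_{s,k}(Y)\ge b_{s+2p,k}(Y^0)-\frac{4(s+p)\varepsilon\ell^2}{p^2}.
\]
For $s\le r$ we have $e^{-\varepsilon(s+2p)}\ge L^{16}/(ek^2)$. Also $1-e^{-\varepsilon R}\ge0.65/L$. Thus \eqref{eq:geometric} yields
\[
 b_{s,k}(Y)\ge\frac{0.155L^{14}-600L^5}{k^2}\ge\frac{0.15L^{14}}{k^2}.
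\]
Since $L^{14}/k^2<10^{-3}$ and $A=1-e^{-b}$, the proposition follows.
\end{proof}

\subsection{A zero-free sector and the variance}
The next lemma combines two known ideas. Saff--Varga \cite{SV} derived zero-free regions for Pad\'e polynomials from their recurrences. Michelen--Sahasrabudhe \cite{MS} bounded cumulants by means of zero-free sectors.

\begin{lemma}[Variance bound]\label{lem:variance}
Let $Y$ be a positive list of length greater than $k$, with $A_{s,k}(Y)\ge\sigma^2>0$ for $1\le s\le r$. Then $f(v)=\log D_{r,k}(Y,e^v)$ satisfies
\begin{equation}\label{eq:variance}
 \boxed{\qquad f''(v)\le\frac2\sigma\bigl(r-f'(v)\bigr)\qquad(v\in\mathbb R).\qquad}
\end{equation}
\end{lemma}
\begin{proof}
Put
\begin{gather*}
 P_s(u)=\frac{D_{s,k}(Y,u)}{D_{s,k}(Y)},\qquad
 Q_s(u)=\frac{D_{s,k+1}(Y,u)}{D_{s,k}(Y)},\\
 \alpha_s=\frac{D_{s,k+1}(Y)}{D_{s,k}(Y)},\qquad
 \beta_s=\frac{D_{s,k-1}(Y)}{D_{s,k}(Y)} .
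\end{gather*}
Then $P_0=Q_0=1$ and $\sigma^2\le\alpha_s\beta_s<1$. The classical recurrences of Frobenius and Baxter \cite{Baxter}, rederived in Appendix~\ref{app:recurrence}, are
\begin{equation}\label{eq:Baxter}
 P_s=P_{s-1}+\beta_suQ_{s-1},\qquad Q_s=uQ_{s-1}+\alpha_sP_{s-1}.
\end{equation}
Thus $z_s=uQ_s/P_s$ satisfies
\[
 z_0=u,\qquad z_s=u\,\frac{z_{s-1}+\alpha_s}{1+\beta_sz_{s-1}} .
\]
The M\"obius map in this formula preserves the upper half-plane. It sends the closed right half-plane into the disc with diameter $[\alpha_s,1/\beta_s]$. On that disc the argument is at most
\[
 \arcsin\frac{1-\alpha_s\beta_s}{1+\alpha_s\beta_s}
 =\frac\pi2-2\arctan\sqrt{\alpha_s\beta_s}\le\frac\pi2-\vartheta,
 \qquad\vartheta:=\frac{\pi\sigma}2 .
\]
Let $0<\arg u\le\vartheta$. By induction, $P_s(u)\ne0$ and $0<\arg z_s\le\pi/2$ for $s\le r$. Moreover
\[
 \arg\frac{P_s}{P_{s-1}}=\arg(1+\beta_sz_{s-1})\ge0,\qquad
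 \arg\frac{Q_s}{uQ_{s-1}}=\arg\Bigl(1+\frac{\alpha_s}{z_{s-1}}\Bigr)\le0,
\]
and $\arg(Q_r/P_r)\ge0$. With arguments continued from the positive axis, this gives
\[
 0\le\arg P_r(u)\le\arg Q_r(u)\le r\arg u .
\]

Hence $G(v,\theta)=r\theta-\arg P_r(e^{v+i\theta})$ is bounded, nonnegative and harmonic on the strip $0\le\theta\le\vartheta$, and it vanishes for $\theta=0$. The Cauchy--Riemann equations and the Poisson formula for the strip give
\[
 r-f'(v)=\partial_\theta G(v,0)
 =\frac\pi{4\vartheta^2}\int_{\mathbb R}
 \frac{G(t,\vartheta)\,\D t}{\cosh^2\bigl(\pi(v-t)/(2\vartheta)\bigr)} .
\]
The logarithmic $v$-derivative of the kernel is at most $\pi/\vartheta=2/\sigma$ in absolute value. This proves \eqref{eq:variance}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: the large shifts}\label{sec:large}
\subsection{The size of the positive part}
Put $K=L^3/(4k)$. We first show that
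\begin{equation}\label{eq:holes}
 r-\partial_j\varphi(y')\le Kt_j^2\quad\text{for all $j$, whenever }
 \max_i|y_i'-y_i|\le\tfrac12 .
\end{equation}
Write $T=t_k$. By (Z3) and \eqref{eq:height},
\[
 \sum_{b>k}x_b\le2\int_T^\infty\frac{N(t)}{t^3}\,\D t\le\frac{3k}{T^2}.
\]
If $t_j\le T/3$, then $e^{y_b'-y_j'}\le e\,x_bt_j^2<1/3$ for $b>k$. Lemma~\ref{lem:mean}(a) then bounds the left side of \eqref{eq:holes} by $13kt_j^2/T^2$. If $t_j>T/3$, the left side is at most $r\le9kLt_j^2/T^2$. Since $T>6k/L$, \eqref{eq:holes} holds in both cases.

\begin{lemma}\label{lem:Psi}
We have $\log\E\Psi\le2L^3+2$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cost} with $B=kL^2$, so that $B\ge H$ and $\log B\le1.25L$. By \eqref{eq:cover}, the pairs with $t_j>B$ contribute at most $1.5r(\log B)/B\le2$.

For the others, put $\nu_j^\pm=r-\mu(y_j\pm h_j)$. Inequality \eqref{eq:holes} at $y^*$ gives $\nu_j^\pm\le Kt_j^2$. Hence
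\[
 h_j\int_{I_j}\D\mu=\frac2{t_j}(\nu_j^--\nu_j^+)
 \le4\sqrt K\Bigl(\sqrt{\nu_j^-}-\sqrt{\nu_j^+}\Bigr).
\]
The monotone function $\sqrt{r-\mu}$ has total variation at most $\sqrt r$, and these intervals cover each point at most $L$ times. Their total contribution is therefore at most $4L\sqrt{Kr}\le2L^3$.
\end{proof}

\subsection{Long runs}
Call a $j$-run \emph{long} if its length exceeds $t_j$.

\begin{lemma}\label{lem:runs}
Let $j\in\Pcal$. If there is no long $j$-run, then $\chi_j\ge1/\psi_j(h_j)$. If $t_j\ge L^4$, then
\begin{equation}\label{eq:tail}
 \Prob(\text{there is a long $j$-run})\le(r+1)e^{-L^4/12}.
\end{equation}
\end{lemma}
\begin{proof}
For $v=p/t_j\in[-1,1]$ we have
\[
 \cos(p\theta_j)\cosh(ph_j)\ge(1-0.6v^2)(1+2v^2)\ge1 .
\]
The inequality between the arithmetic and harmonic means, applied to each run, proves the first assertion.

For the second, let $f(v)$ be the value of $\varphi$ when the single coordinate $y_j$ is increased by $v$. Proposition~\ref{prop:A}, Lemma~\ref{lem:variance} and \eqref{eq:holes} give
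\[
 f''(v)\le\frac{2Kt_j^2}\sigma=\frac{3t_j^2}{2L^4}\qquad(|v|\le\tfrac12).
\]
Take $h=L^4/(6t_j)\le1/6$. The variables $m_j$ and $m_{j+1}$ have the same law, because $x_j=x_{j+1}$. By \eqref{eq:Psi} and the Cauchy--Schwarz inequality,
\[
 \log\E\psi_j(h)\le\tfrac12\bigl(f(2h)+f(-2h)-2f(0)\bigr)
 \le\frac{3h^2t_j^2}{L^4}=\frac{L^4}{12}.
\]
A long $j$-run forces $\psi_j(h)\ge e^{ht_j}/(r+1)=e^{L^4/6}/(r+1)$. Markov's inequality gives \eqref{eq:tail}.
\end{proof}

\subsection{The lowest zeros}
If $L\le1000$, then $L^4<H$, and \eqref{eq:tail} applies to every pair. In that case put $J=0$ and $\chi_0=1$.

If $L>1000$, then $k>L^{100}$, and we treat the lowest zeros as one block. Put $T_1=L^{10}$ and $J=N(T_1)$. Let $\nu$ be the shape occupied by the letters $1,\ldots,J$, and set
\[
 \chi_0=\frac{s_\nu(w_1,\ldots,w_J)}{s_\nu(x_1,\ldots,x_J)}\in[-1,1].
\]
In both cases, summing first over the fillings of the block turns \eqref{eq:average} into
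\begin{equation}\label{eq:block}
 \mathcal Q=\E\Bigl[\chi_0\prod_{j\in\Pcal,\ j>J}\chi_j\Bigr].
\end{equation}

\begin{lemma}\label{lem:low}
We have $\Prob(\chi_0<\frac12)\le e^{1-L^4/2}$.
\end{lemma}
\begin{proof}
We may assume $L>1000$. Let $\lambda$ be the complement of $\nu$ in $(r^J)$, that is, $\lambda_i=r-\nu_{J+1-i}$. Its size is $d=\sum_{j\le J}(r-m_j)$. Since $w_1\cdots w_J=x_1\cdots x_J$, complementation gives
\begin{equation}\label{eq:complement}
 \chi_0=\frac{s_\lambda(\tau_1^2,\ldots,\tau_J^2)}{s_\lambda(t_1^2,\ldots,t_J^2)}.
\end{equation}
By (Z3), $J\le T_1^2$ and $N(T_1)-N(T_1/2)\ge T_1$. Hence $S=\sum_{j\le J}t_j^2\ge T_1^3/4$. For either list in \eqref{eq:complement}, the power sums are real and satisfy
\[
 S(1-4/T_1)\le p_1\le S,\qquad|p_i|\le S^i(4/T_1)^{i-1}.
\]

Expand $s_\lambda$ in power sums by Frobenius' formula, as a sum over the permutations of $d$ objects. The identity contributes $f^\lambda p_1^d/d!$, where $f^\lambda$ is the degree of the character. Every character value is at most $f^\lambda$ in modulus. Counting permutations by their number of cycles, we see that the others contribute in modulus at most
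\[
 \frac{f^\lambda S^d}{d!}\Bigl(\prod_{i<d}(1+4i/T_1)-1\Bigr)
 \le\frac{f^\lambda S^d}{d!}\bigl(e^{2d^2/T_1}-1\bigr).
\]
If $d\le L^4$, the numerator and denominator of \eqref{eq:complement} are thus both within one per cent of $f^\lambda S^d/d!$. In particular $\chi_0\ge\frac12$.

Finally, lower $y_1,\ldots,y_J$ simultaneously by an amount running from $0$ to $\frac12$, and integrate \eqref{eq:holes}. This gives
\[
 \log\E e^{d/2}\le\tfrac12JKT_1^2\le L^{43}/k\le1 .
\]
Hence $\Prob(d>L^4)\le e^{1-L^4/2}$.
\end{proof}

\subsection{Completion of the proof}
Let $\Gcal$ be the event that $\chi_0\ge\frac12$ and that there is no long $j$-run with $j>J$. A long $j$-run requires $t_j<r$, which leaves at most $N(kL)\le kL^2$ indices. By Lemmas~\ref{lem:runs} and~\ref{lem:low}, and since $L>27.6$,
\[
 \Prob(\Gcal^c)\le k^3e^{-L^4/12}\le e^{-2.2L^3}.
\]
The integrand of \eqref{eq:block} is at least $1/(2\Psi)$ on $\Gcal$ and at least $-1$ everywhere. The Cauchy--Schwarz inequality and Lemma~\ref{lem:Psi} give
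\begin{equation}\label{eq:final}
 \boxed{\quad
 \mathcal Q\ge\frac{\Prob(\Gcal)^2}{2\,\E\Psi}-\Prob(\Gcal^c)
 \ge\tfrac14e^{-2L^3-2}-e^{-2.2L^3}>e^{-3L^3}.\quad}
\end{equation}
This bound does not depend on $n$. Together with Proposition~\ref{prop:small}, it proves Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:converse}: an oscillating null vector}
Schoenberg \cite{SchoenbergZeros} located the zeros of multiply positive polynomials by counting sign changes of geometric sequences. We localize that argument near one zero of $\Xi$.

We may assume $\eta\le1$. Implied constants may depend on $\eta$, and the letters $k,n,r,s,T$ are now redefined. Let $\tau_*$ be a nonreal zero with $T=\Re\tau_*$ large, and put $w=\tau_*^{-2}$ and $\theta=|\arg w|$. Call $\tau_j$ \emph{low} if $\Re\tau_j\le T-3$, \emph{high} if $\Re\tau_j\ge T+3$, and \emph{middle} otherwise. Let $k$ and $n$ be the numbers of low and of middle zeros. By (Z3),
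\begin{equation}\label{eq:sizes}
 k\log k\sim\frac{T\log^2T}{2\pi},\qquad n=O(\log T).
\end{equation}
Put
\[
 r=\lfloor(1+\eta)k\log k\rfloor,\qquad s=r+n,\qquad
 p_0=\Bigl(\frac12+\frac\eta4\Bigr)k\log k .
\]

\subsection{The bound on sign changes}
Consider the $r\times s$ matrix $(a_{k+p-i})$, with $0\le i<r$ and $0\le p<s$. A minor formed from its first $r'$ rows and from consecutive columns equals some $D_{r',k+p}$, so it is positive by hypothesis. Fekete's lemma then shows that all $r\times r$ minors are positive. Consequently every nonzero real null vector has at least $r$ sign changes, zero terms being discarded. For these two standard facts see \cite[Chapters~2 and~5]{Karlin}.

Alternating the signs, we find that a real solution of
\begin{equation}\label{eq:null}
 \sum_{p=0}^{s-1}(-1)^pa_{k+p-i}\,v_p=0\qquad(0\le i<r)
\end{equation}
has at most $s-1-r=n-1$ sign changes. We shall construct a solution that is almost a geometric sequence with ratio $w^{-1}$ for $p_0\le p\le s-p_0$.

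\subsection{Factorization and two contours}
Define $\sC(u)=\prod_{\rm middle}(u-w_j)$ and
\[
 \sA(u)=\prod_{\rm low}\frac{u-w_j}{w-w_j},\qquad
 \sB(u)=\Bigl(\frac uw\Bigr)^{-s}\prod_{\rm high}\frac{1-w_j/u}{1-w_j/w}.
\]
Then $\sA(w)=\sB(w)=1$ and $\sC(w)=0$. With a nonzero constant $c_0$,
\begin{equation}\label{eq:factor}
 u^kF(-1/u)=c_0\,u^r\sA(u)\sB(u)\sC(u).
\end{equation}

From the half-annulus $\Re\tau\ge0$, $(1-\eta/4)T\le|\tau|\le(1+\eta/4)T$, remove the points with $|\Im\tau|<1$ and $|\Re\tau-T|>2$. The map $u=\tau^{-2}$ sends the remainder onto a closed ring containing $w$. Let $\Gamma_0$ and $\Gamma_\infty$ be its inner and outer boundary curves, oriented positively.

The high $w_j$ lie inside $\Gamma_0$ and the low $w_j$ lie outside $\Gamma_\infty$. On both curves $|u|\asymp|w|$, and both have length $O(|w|)$. Their distances from each other and from $w$ are $\gg|w|/T$.

\begin{lemma}\label{lem:contours}
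There is $c=c(\eta)>0$ such that, with $\delta=e^{-c\log^2T}$ and for $p_0\le p\le s-p_0$,
\begin{align*}
 |(u/w)^p\sA(u)|&\le\delta,&|(u/w)^p\sB(u)|&\ge\delta^{-1}&&(u\in\Gamma_0),\\
 |(u/w)^p\sA(u)|&\ge\delta^{-1},&|(u/w)^p\sB(u)|&\le\delta&&(u\in\Gamma_\infty).
\end{align*}
\end{lemma}
\begin{proof}
Work in the variable $\tau$. A point on a straight part of either curve is joined to $\tau_*$ by a vertical segment of length at most $3/2$, followed by a horizontal segment of length at least $2$. This path stays at distance at least $1/2$ from all low and high zeros. On it,
\begin{align*}
 \frac{\D}{\D\tau}\log(u^p\sA)&=-\frac{2p}\tau
 +\sum_{\rm low}\frac1{\tau-\tau_j}+O(\log T),\\
 \frac{\D}{\D\tau}\log(u^p\sB)&=\frac{2(s-p)}\tau
 +\sum_{{\rm high},\ t_j\le3T}\frac1{\tau-\tau_j}+O(\log T).
\end{align*}
An interval of length $v$ in $[0,3T]$ contains at most $\frac v{2\pi}\log T+O(\log T)$ of the numbers $\Re\tau_j$. Hence the imaginary parts of both derivatives are $O(\log T)$.

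In the real parts, the zeros to the left and to the right of $\tau$ contribute with opposite signs. By partial summation, each group contributes at most $\frac1{2\pi}\log^2T+O(\log T)$ in absolute value. On the other hand, \eqref{eq:sizes} gives
\[
 \Re\frac{2p_0}\tau\ge\Bigl(\frac{1+\eta/2}{1+\eta/4}-o(1)\Bigr)\frac{\log^2T}{2\pi}.
\]
So, as $\Re\tau$ increases, $\log|u^p\sA|$ decreases and $\log|u^p\sB|$ increases, each at a rate $\gg\log^2T$. The vertical segment changes them by only $O(\log T)$. This proves the lemma on the straight parts.

On the circular arcs, and at $\tau=\tau_*$, every low or high zero with $t_j\le3T$ satisfies
\[
 |\tau+\tau_j|\asymp T,\qquad 1+\bigl||\tau|-t_j\bigr|\ll|\tau-\tau_j|\ll T .
\]
For $t_j>3T$ we have $\log|1-\tau^2/\tau_j^2|=O(T^2/t_j^2)$. Summation shows that $\log|\sA|$ and $\log|(u/w)^s\sB|$ are $O(T\log T)$ on the arcs. There $\bigl|\log|u/w|\bigr|\gg1$, while $p$ and $s-p$ are $\gg T\log^2T$. Thus the powers of $u/w$ dominate and give the stated bounds.
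\end{proof}

In particular, $|\sA/\sB|\le\delta^2$ on $\Gamma_0$ and $|\sB/\sA|\le\delta^2$ on $\Gamma_\infty$.

\subsection{Construction of the null vector}
We solve a coupled pair of equations of the kind used for Toeplitz determinants in \cite{BO}:
\begin{align*}
 f(u)&=\frac1{u-w}+\frac1{2\pi i}\int_{\Gamma_0}
 \frac{g(z)\sA(z)}{\sB(z)}\frac{\D z}{z-u}&&(u\text{ outside }\Gamma_0),\\
 g(u)&=-\frac1{u-w}-\frac1{2\pi i}\int_{\Gamma_\infty}
 \frac{f(z)\sB(z)}{\sA(z)}\frac{\D z}{z-u}&&(u\text{ inside }\Gamma_\infty).
\end{align*}
The unknowns are the continuous functions $f|_{\Gamma_\infty}$ and $g|_{\Gamma_0}$. In the supremum norm, both integral operators have norm $O(T\delta^2)$. The contraction principle gives a solution, and both unknowns are $O(T/|w|)$.

Put $V=f/\sA+g/\sB$ in the ring. The poles at $w$ cancel. By the jump relation for Cauchy integrals, $f+g\sA/\sB$ continues holomorphically to the interior of $\Gamma_0$, where $\sA\ne0$. Likewise $g+f\sB/\sA$ continues to the exterior of $\Gamma_\infty$, where $\sB\ne0$, and it is $O(1/u)$ at infinity. Hence $V$ is entire and is $O(u^{s-1})$, so that
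\[
 V(u)=\sum_{p=0}^{s-1}v_pu^p .
\]

By \eqref{eq:factor},
\[
 c_0^{-1}u^kF(-1/u)V(u)=u^r\sB\sC f+u^r\sA\sC g .
\]
The first term on the right is holomorphic outside $\Gamma_0$ and is $O(1/u)$ at infinity. The second is holomorphic inside $\Gamma_\infty$ and is $O(u^r)$ at the origin. So the Laurent coefficients of $u^0,\ldots,u^{r-1}$ on the left vanish. These are exactly the equations \eqref{eq:null}.

To compute $v_p$, integrate $V(u)u^{-p-1}$ over a curve in the ring that surrounds $\Gamma_0$ and $w$. Move the term containing $f$ out to $\Gamma_\infty$ and the term containing $g$ in to $\Gamma_0$. This gives
\[
 v_p=-w^{-p-1}+\frac1{2\pi i}\int_{\Gamma_\infty}\frac{f\,\D u}{u^{p+1}\sA}
 +\frac1{2\pi i}\int_{\Gamma_0}\frac{g\,\D u}{u^{p+1}\sB}.
\]
By Lemma~\ref{lem:contours},
\begin{equation}\label{eq:vp}
 \boxed{\qquad v_p=-w^{-p-1}\bigl(1+O(T\delta)\bigr)\qquad(p_0\le p\le s-p_0).\qquad}
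\end{equation}

\subsection{Completion of the proof}
The real vector $(\Re v_p)$ also solves \eqref{eq:null}. By \eqref{eq:vp},
\[
 -|w|^{p+1}\Re v_p=\cos((p+1)\theta)+o(1)
\]
uniformly on an interval of length at least $\frac\eta3k\log k$. Since $\theta=O(1/T)$, this vector has at least $\frac\eta{3\pi}\theta k\log k-O(1)$ sign changes. It has at most $n-1$. By \eqref{eq:sizes},
\[
 \theta\ll\frac1{T\log T},\qquad|\Im\tau_*|\ll T\theta\ll\frac1{\log T}.
\]
This is \eqref{eq:converse}, and the finiteness assertion follows at once.

By Backlund's criterion \cite[\S13.5]{Titchmarsh}, the Lindel\"of Hypothesis holds if, for each $\sigma>\frac12$, there are $o(\log T)$ zeros with $\beta\ge\sigma$ and $T\le\gamma\le T+1$. Here there are eventually none. Theorem~\ref{thm:converse} is proved.\qed

\section{Tur\'an consequence and scope}\label{sec:scope}
The Tur\'an determinants of $(a_k)$ are the consecutive minors of the Hankel matrix $(a_{i+j})_{i,j\ge0}$. Theorem~\ref{thm:main} determines the sign of every minor of this matrix, with no exceptional range.

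\begin{corollary}[Tur\'an determinants of all orders]\label{cor:Hankel}
For every $r\ge1$ and all integers $0\le i_1<\cdots<i_r$ and $0\le j_1<\cdots<j_r$,
\[
 \boxed{\qquad(-1)^{r(r-1)/2}\det\bigl(a_{i_p+j_q}\bigr)_{p,q=1}^r>0 .\qquad}
\]
\end{corollary}
\begin{proof}
Reverse the rows of $(a_{i+j})_{0\le i,j\le n}$. The consecutive minors of the resulting matrix $(a_{n+j-i})$ are numbers $D_{r,k}$ with $r\le k+1$. They are positive by Theorem~\ref{thm:main}, because $\log k-8\log\log k>1.07$ for $k>10^{12}$. By Fekete's criterion \cite[Chapter~2]{Karlin}, a matrix whose consecutive minors are positive has all minors positive. Restoring the order of the rows produces the stated sign.
\end{proof}

Both theorems use only (Z1)--(Z3) and the symmetry of the zeros under conjugation. Adjoin to the $\tau_j$ the points $10^{13m}\pm i/4$, $m\ge1$. This adds less than $0.07\log t$ to $N(t)$, so by \eqref{eq:Backlund} the three properties persist. The minors of the new product are positive throughout the range of Theorem~\ref{thm:main}. By the proof of Theorem~\ref{thm:converse}, for each $\eta>0$ it has nonpositive minors with $k$ arbitrarily large and $r\le(1+\eta)k\log k$. The leading constant in \eqref{eq:range} is therefore optimal for this class of functions. We do not claim that the coefficient $8$ is optimal.

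Other consequences of the Riemann Hypothesis have been established by different methods. They include the infinite log-concavity of $(a_k)$ by Liu--Mao \cite{LM} and the hyperbolicity of Jensen polynomials at large shifts \cite{GORZ,Holland}. Sra \cite{Sra} proves total positivity of a large fixed order for densities attached to $1/\Xi$, together with a converse concerning zeros. The inequalities \eqref{eq:problem} remain open for $k>10^{12}$ beyond the range \eqref{eq:range}, and that remaining family is equivalent to the Riemann Hypothesis.

\appendix
\section{Algebra behind the variance bound}
\subsection{The geometric solution}\label{app:geometric}
Put $g(d)=(1-q^{s+d})/(1-q^d)$. The principal specialization of the Schur function gives
\[
 D_{s,\kappa}(1,q,\ldots,q^{n-1})=q^{s\kappa(\kappa-1)/2}\prod_{1\le i\le\kappa<j\le n}g(j-i).
\]
Hence
\[
 \frac{D_{s,\kappa+1}}{D_{s,\kappa}}
 =q^{s\kappa}\,\frac{g(1)\cdots g(n-\kappa-1)}{g(1)\cdots g(\kappa)},
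 \qquad
 A_{s,\kappa}=\frac{q^s}{g(\kappa)\,g(n-\kappa)} .
\]
The case $n=2R$, $\kappa=R$ is \eqref{eq:central}.

\subsection{The recurrences}\label{app:recurrence}
Write $e_i=e_i(Y)$. Form the matrix with columns indexed by $0\le i\le s$, with first row $((-u)^i)$ and further rows $(e_{k+i-j})$ for $1\le j\le s$. Add $u$ times each column to the next one, working from right to left. This shows that its determinant is $D_{s,k}(Y,u)$. The coefficients $c_i$ of $P_s$ therefore satisfy
\begin{equation}\label{eq:orth}
 \sum_i(-1)^ic_i\,e_{k+i-j}=0
\end{equation}
for $1\le j\le s$. In the same way, those of $Q_s$ satisfy \eqref{eq:orth} for $0\le j\le s-1$.

It follows that $P_s$, $Q_s$, $P_{s-1}$ and $uQ_{s-1}$ all satisfy \eqref{eq:orth} for $1\le j\le s-1$. Since $D_{s-1,k}(Y)\ne0$, a polynomial of degree at most $s$ with this property is determined by $(c_0,c_s)$. For the four polynomials these pairs are $(1,\beta_s)$, $(\alpha_s,1)$, $(1,0)$ and $(0,1)$. This proves \eqref{eq:Baxter}.

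\end{document}
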